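\documentclass[a4paper,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=80pt]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\s}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\vep}{\varepsilon}
\newcommand{\ox}{\otimes}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Main Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{cor*}{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Strong $1$-Boundedness without the Determinant Class Condition}
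\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By results of Jung and Shlyakhtenko, one can prove strong $1$-boundedness by finding polynomial relations whose free Jacobian has maximal rank and is of determinant class.
We show that the determinant class condition can be omitted.
Consequently, every infinite finitely presented group or unimodular discrete quantum group with vanishing first $L^2$-Betti number has a strongly $1$-bounded von Neumann algebra, with no soficity assumption.
We move the microstates onto a real algebraic variety of small dimension and count them with B\'ezout's theorem.
This bounds the $1$-bounded entropy explicitly in terms of the degrees and ranks of the relations alone, and it also applies to infinite presentations under a summability condition.
\end{abstract}

\maketitle

\section{Introduction}

A basic way to tell a finite von Neumann algebra apart from the free group factors is to show that it is strongly $1$-bounded in the sense of Jung \cite{J07}.
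For finitely generated diffuse algebras this means that Hayes' $1$-bounded entropy $h$ is not $+\infty$ \cite{H18}.
The recently announced isomorphism of the free group factors \cite{O1} implies that free entropy dimension depends on the choice of generators.
The quantity $h$ does not, which makes it the more important to know when it is finite.

The expected answer is cohomological.
For Connes embeddable groups, strong $1$-boundedness is believed to be governed by the vanishing of the first $L^2$-Betti number (see \cite[Section 5]{C23}).
The available general criterion is due to Jung \cite{J16} and Shlyakhtenko \cite{S16}, and was developed further in \cite{HJK2,MS25}.
It asks for polynomial relations $F(X)=0$ among the generators $X_1,\dots,X_n$ such that the free Jacobian $\partial F(X)$ has rank $n-1$ and is of determinant class.
The rank condition expresses the vanishing of the Betti number.
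The determinant class condition is an additional analytic hypothesis, and we prove that it is not needed.

\begin{thm*}[See Theorem \ref{thm:MR}]
Let $X_1,\dots,X_n$ be self-adjoint generators of a diffuse tracial von Neumann algebra $(\s M,\tau)$, and let $r_d$ be the rank of the free Jacobian of all their polynomial relations of degree at most $d$.
Then
\[
h(\s M)\leq\sum_{d=1}^\infty (n-1-r_d)\log\Bigl(1+\frac1d\Bigr).
\]
In particular, if relations of degree at most $m$ have rank $n-1$, then $\s M$ is strongly $1$-bounded and $h(\s M)\leq (n-1)\log m$.
\end{thm*}

\noindent
For group algebras this has the following consequence.

\begin{cor*}[See Corollary \ref{cor:G}]
Let $\bb G$ be an infinite discrete group or unimodular discrete quantum group whose group algebra is finitely presented.
If $\beta_1^{(2)}(\bb G)=0$, then $\s L\bb G$ is strongly $1$-bounded.
In particular it is not isomorphic to an interpolated free group factor.
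\end{cor*}

Special cases were known where the determinant could be controlled.
For sofic groups this is done by a theorem of Elek and Szab\'o \cite{ES05}, and the corollary is then due to Shlyakhtenko \cite{S16}.
No comparable general tool is available for quantum groups.
Brannan and Vergnioux \cite{BV18} treated the free orthogonal quantum groups $\bb FO_N$ by a spectral analysis of the quantum Cayley tree.
Elzinga \cite{E20} extended this to the other unimodular family $\bb FO^J_{2N}$, and the result was transferred to certain quantum automorphism groups in \cite{BEHY}.
Groups with property (T) \cite{HJK1} and finitely presented inner amenable groups \cite{HK26} were handled by arguments specific to those classes.
For general algebras the determinant class condition can fail.
It does so for the commutation relation of two self-adjoint operators whose joint distribution is diffuse and has infinite logarithmic energy.

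The earlier proofs pass through all scales, and at scale $\theta$ they pay for the singular values of the Jacobian that lie below $\theta$.
The determinant class condition says that the total is finite.
We instead discard the small singular values once, by keeping slightly fewer scalar equations than the rank allows.
What remains defines a real algebraic variety, and B\'ezout's theorem bounds its complexity however badly conditioned the equations are.
The covering estimate that we use is of a kind going back to Vitushkin (see \cite{YC04,L15}).
We prove the version needed here, because its dependence on the dimension is essential.

Two difficulties have to be overcome.
First, microstates solve the relations only approximately and only in $2$-norm, so Newton's method need not lead to an exact solution.
We show by a volume argument that a sufficient proportion of them lie close to one common level set of the retained equations.
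Second, $h$ counts unitary orbits, whose size is governed by another determinant.
We select a point on each orbit by maximising a Gaussian linear functional.
The selected points satisfy linear equations, which do not contribute to the B\'ezout number.
As a result we also need no generator of finite free entropy, which was the second ingredient in \cite{BV18,E20}.

Some control on the degrees is necessary: using \cite{O2}, we show that every separable II$_1$ factor has generators with $r_d\to n-1$.
Our method concerns microstates only, and does not give the non-microstates version of the criterion in \cite{S16}.
It also does not address the converse of the corollary.

Section \ref{sec:prelim} collects definitions and standard tools.
Section \ref{sec:count} bounds the number of separated approximate solutions of a polynomial system, and Section \ref{sec:orbit} deals with the unitary orbits.
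Section \ref{sec:MR} contains the main result, its consequences, and the example just mentioned.

\section{Preliminaries}\label{sec:prelim}

Throughout, $(\s M,\tau)$ is a von Neumann algebra with a faithful normal tracial state, generated by a self-adjoint tuple $X=(X_1,\dots,X_n)$.
After rescaling we assume $\|X_i\|<1$.
We write $\tr$ for the normalised trace on $M_k(\C)$.
The space $E_k=(M_k(\C)_{\mathrm{sa}})^n$ is Euclidean of dimension $nk^2$, with inner product $\langle Y,Y'\rangle=\sum_i\tr(Y_iY_i')$ and norm $\|\cdot\|_2$.
We put $\|Y\|_\infty=\max_i\|Y_i\|$.
Linear maps between Euclidean spaces carry the operator norm.
Such a map has at least $t$ singular values $\geq\theta$ exactly when it is bounded below by $\theta$ on a subspace of dimension at least $t$.
A set is \emph{$\vep$-separated} if its distinct points are at distance at least $\vep$.

\subsection{Microstates and $1$-Bounded Entropy}

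Let $\Gamma(X;\ell,k,\gamma)$ consist of the $Y\in E_k$ with $\|Y\|_\infty\leq1$ whose moments up to degree $\ell$ are within $\gamma$ of those of $X$.
A statement holds for \emph{sufficiently good} microstates if it holds on $\Gamma(X;\ell,k,\gamma)$ for some $\ell,\gamma$ and all large $k$.
Let $K_\vep$ be the covering number by $\|\cdot\|_2$-balls of radius $\vep$, and let $K^{\mathrm{orb}}_\vep$ be the covering number by unitary conjugation orbits of such balls.
Define
\begin{align*}
\bb K_\vep(X)&=\inf_{\ell,\gamma}\limsup_{k\to\infty}k^{-2}\log K_\vep(\Gamma(X;\ell,k,\gamma)),\\
h_\vep(X)&=\inf_{\ell,\gamma}\limsup_{k\to\infty}k^{-2}\log K^{\mathrm{orb}}_\vep(\Gamma(X;\ell,k,\gamma)),
\end{align*}
with $\log0=-\infty$.
The tuple $X$ is \emph{$\alpha$-bounded} if $\bb K_\vep(X)\leq\alpha|\log\vep|+K$ for some $K$ and all small $\vep$ \cite[Corollary 1.4]{J07}.
For diffuse $\s M$, the \emph{$1$-bounded entropy} $h(\s M)=\sup_\vep h_\vep(X)$ does not depend on $X$, and $\s M$ is strongly $1$-bounded if and only if $h(\s M)<\infty$ (see \cite[Appendix A]{H18} and \cite[Section 2]{HJK1}).
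Both covering numbers are bounded by the size of a maximal $\vep$-separated subset, for the corresponding distance.

\subsection{Relations and $L^2$-Betti Numbers}

For a tuple $F=(F_1,\dots,F_q)$ of noncommutative polynomials in $n$ self-adjoint indeterminates, the \emph{free Jacobian} is the matrix of free difference quotients
\[
\partial F(X)=(\partial_iF_j(X))_{j,i}\in M_{q\times n}(\s M\bar\ox\s M^\op).
\]
Its \emph{rank} is the von Neumann dimension of the closure of its range, a number in $[0,n]$.

The \emph{relations} of $X$ are the polynomials that vanish at $X$.
They form a self-adjoint ideal.
For $d\geq1$, fix a finite tuple $F^{(d)}$ of self-adjoint polynomials spanning the relations of degree at most $d$, and put
\[
r_d=\rank\partial F^{(d)}(X),\qquad b_d=n-1-r_d .
\]
The sequence $r_d$ is nondecreasing.

Let $\s A$ be the unital algebra generated by $X$, and put $\s A^e=\s A\ox\s A^\op$.
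The $L^2$-Betti numbers $\beta_j^{(2)}(\s A,\tau)$ of Connes and Shlyakhtenko \cite{CS05} are the dimensions of the Hochschild homology groups of $\s A$ with coefficients in $\s M\bar\ox\s M^\op$.
If $(F_j)_{j\in J}$ generates the ideal of relations, there is an exact sequence
\[
\bigoplus_{J}\s A^e\longrightarrow(\s A^e)^n\longrightarrow\s A^e\longrightarrow\s A\longrightarrow0 ,
\]
whose first two maps are given by the free Jacobian and by $(X_i\ox1-1\ox X_i^\op)_i$.
The second map has rank $1-\beta_0^{(2)}(\s A,\tau)$.
This equals $1$ exactly when the coarse bimodule $L^2\s M\ox L^2\s M$ has no nonzero central vector, that is, when $\s M$ is diffuse.
In that case
\begin{equation}\label{eq:betti}
b_d\searrow\beta_1^{(2)}(\s A,\tau),
\end{equation}
and $b_m=\beta_1^{(2)}(\s A,\tau)$ if the ideal of relations is generated in degree at most $m$.
For the algebra of a discrete group or of a unimodular discrete quantum group, these Betti numbers are the usual ones \cite{CS05,K08}.

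A self-adjoint tuple $F$ defines a polynomial map from $E_k$ to $(M_k(\C)_{\mathrm{sa}})^q$.
Its derivative satisfies
\begin{equation}\label{eq:lip}
\|dF(Y)\|\leq C_0,\qquad \|dF(Y)-dF(Y')\|\leq C_0\|Y-Y'\|_\infty
\qquad(\|Y\|_\infty,\|Y'\|_\infty\leq2),
\end{equation}
with $C_0$ independent of $k$.
We also use the map $\ad_Y\colon M_k(\C)_{\mathrm{sa}}\to E_k$ given by $\ad_Y(H)=(i[H,Y_j])_j$.
The next lemma is standard (compare \cite{J16,HJK2}).
It gives no information on how $\theta$ depends on $\kappa$, and we will need none.

\begin{lem}\label{lem:sv}
Let $F$ be self-adjoint, $r=\rank\partial F(X)$, and $\kappa>0$.
There is $\theta>0$ such that $dF(Y)$ has at least $(r-\kappa)k^2$ singular values $\geq\theta$ for all sufficiently good microstates $Y$.
If $\s M$ is diffuse, the same holds for $\ad_Y$ with $r=1$.
\end{lem}

\begin{proof}
The complexification of $dF(Y)$ is $\partial F(Y)$, acting by left and right multiplication.
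Give each eigenvalue of $dF(Y)^*dF(Y)$ mass $k^{-2}$.
The resulting measure has uniformly bounded support, and its moments are polynomials in the moments of $Y$.
It therefore approaches the spectral measure $\mu$ of $\partial F(X)^*\partial F(X)$ with respect to $\tau\ox\tau\ox\Tr$.
Since $\mu((0,\infty))=r$, we can choose $\theta$ with $\mu((\theta^2,\infty))>r-\kappa$, and the mass of an open set is lower semicontinuous.
The argument for $\ad_Y$ is the same.
\end{proof}

\subsection{Three Standard Tools}\label{ssec:tools}

We use the following facts.

\begin{enumerate}[(i)]
\item \emph{The bihomogeneous B\'ezout bound} \cite{MS87}.
Consider $a+b$ polynomial equations in $(y,\lambda)\in\C^a\times\C^b$, the $i$-th having degree at most $\alpha_i$ in $y$ and at most $\beta_i$ in $\lambda$.
The number of isolated solutions is at most the coefficient of $u^av^b$ in $\prod_i(\alpha_iu+\beta_iv)$.

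\item \emph{Gaussian matrices} \cite[Theorems II.11 and II.13]{DS01}.
Let $a\leq b$.
With probability at least $1-2e^{-t^2/2}$, the singular values of an $a\times b$ matrix of independent standard real Gaussians lie in $[\sqrt b-\sqrt a-t,\sqrt b+\sqrt a+t]$.
A Gaussian vector $A\in E_k$ with covariance $k^{-2}I$ is a tuple of independent GUE matrices.
Thus $\E\|A\|_\infty$ is bounded in $k$, and $\|A\|_\infty\leq3$ with probability tending to $1$.

\item \emph{Alexandrov's theorem} \cite[Chapter 6]{EG}.
A convex function $\varphi$ on a Euclidean space has a second order Taylor expansion almost everywhere.
The Hessian $\nabla^2\varphi$ in this expansion is the absolutely continuous part of the distributional Hessian, which is a positive matrix-valued measure.
\end{enumerate}

\section{Counting Approximate Solutions}\label{sec:count}

\subsection{Separated Points on a Variety}

The point of the following estimate is that, apart from the product of the degrees, the exponent is the dimension of the variety.

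\begin{lem}\label{lem:var}
Let $G=(G_1,\dots,G_s)\colon\R^D\to\R^s$ be a polynomial map with $\deg G_i\leq d_i$, where $1\leq d_i\leq m$ and $1\leq s<D$.
Let $c$ be a regular value of $G$, put $q=D-s$, and let $0<\vep\leq R$.
An $\vep$-separated subset of $V=G^{-1}(c)$ in the ball of radius $R$ about the origin has at most
\[
d_1\cdots d_s\left(\frac{140\,mR}{\vep}\Bigl(\frac Dq\Bigr)^{3/2}\right)^{q}
\]
elements.
\end{lem}

\begin{proof}
Tile $\R^D$ by closed cubes of side $\vep/(2\sqrt D)$, so that each cube contains at most one of the given points.
Call an affine subspace a \emph{flat} of codimension $j$ if it is obtained by fixing $j$ coordinates at grid values.
By Sard's theorem, applied to the coordinate projections of the manifold $V$, we can translate the grid so that every flat is transverse to $V$.
In particular $V$ misses all flats of codimension greater than $q$.

Take a cube containing one of the given points, and a face of it of least dimension that meets $V$ (possibly the cube itself).
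The face spans a flat $L$ of codimension $j\leq q$.
Since $V$ misses the boundary of this face, the relative interior of the face contains a compact connected component of $V\cap L$.
A component arises in this way from at most $2^j$ cubes.

We bound the number of compact components of $V\cap L$.
By transversality, $c$ is a regular value of $G|_L$.
Choose a linear form $f$ on $L$ that is a Morse function on $V\cap L$.
Each compact component contains a critical point of $f$.
This gives a nondegenerate, hence isolated, solution $(y,\lambda)\in L\times\R^s$ of
\[
G(y)=c,\qquad\sum_i\lambda_i\,d(G_i|_L)(y)=f .
\]
Here there are $s$ equations of bidegrees at most $(d_i,0)$, and $D-j$ equations of bidegree at most $(m,1)$.
By the B\'ezout bound, the number of components is at most
\[
d_1\cdots d_s\binom{D-j}{q-j}m^{q-j}.
\]

It remains to count the flats.
There are $\binom Dj$ choices for the fixed coordinates, and the vector of their values has norm at most $R+\vep/2$.
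The unit ball of $\R^j$ has volume at most $(2\pi e/j)^{j/2}$.
Comparing volumes, the number of such vectors is at most
\[
\Bigl(\frac{17R}{\vep}\sqrt{D/j}\Bigr)^j\leq\Bigl(\frac{17R}{\vep}\sqrt{D/q}\Bigr)^q ,
\]
where the left side is read as $1$ for $j=0$.
Finally,
\[
\sum_{j=0}^q2^j\binom Dj\binom{D-j}{q-j}=3^q\binom Dq\leq\Bigl(\frac{3eD}{q}\Bigr)^q ,
\]
and $51e<140$.
\end{proof}

\subsection{From Approximate to Exact Solutions}

For $0<\vep<1$ and $0<\sigma\leq n$ put
\[
\psi_\vep(\sigma)=\sigma\log\frac{560\,n^2}{\vep\,\sigma^{3/2}} .
\]
This function extends continuously by $\psi_\vep(0)=0$.
In the next proposition, the lower bound $\theta$ on the singular values determines how accurate the approximate solutions have to be, but it does not appear in the conclusion.

\begin{prop}\label{prop:count}
Fix $m\geq1$, numbers $0\leq\varrho_1\leq\dots\leq\varrho_m\leq n$, and constants $0<\kappa<\varrho_m/2$, $0<\vep<1$, $\theta>0$ and $C_0>0$.
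There is $\zeta>0$ such that the following holds for all large $k$.

For $1\leq d\leq m$, let $T_d$ be a polynomial map of degree at most $d$ from $E_k$ to a Euclidean space of dimension at most $C_0k^2$, satisfying \eqref{eq:lip}.
Let $\s Y\subset E_k$ be an $\vep$-separated set such that for all $Y\in\s Y$ and all $d$,
\begin{enumerate}[(a)]
\item $\|Y\|_\infty\leq1$ and $\|T_d(Y)\|\leq\zeta$;
\item $dT_d(Y)$ has at least $(\varrho_d-\kappa)k^2$ singular values $\geq\theta$.
\end{enumerate}
Then
\[
k^{-2}\log|\s Y|\leq\sum_{d=1}^{m-1}(n-\varrho_d+2\kappa)\log\Bigl(1+\frac1d\Bigr)+\psi_\vep(n-\varrho_m+2\kappa)+2\kappa .
\]
\end{prop}

\begin{proof}
The constants $C_1,C_2,\dots$ below depend only on $n$ and the fixed data, and not on $k$, $Y$ or $\zeta$.
Put $D=nk^2$, $S_0=0$, and
\[
S_d=\max\{0,\lfloor(\varrho_d-2\kappa)k^2\rfloor\},\qquad s_d=S_d-S_{d-1},\qquad s=S_m .
\]

\emph{Step 1: choosing the equations.}
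Let $\Lambda_d$ be independent random linear maps from the target of $T_d$ to $\R^{s_d}$, with independent centred Gaussian entries of variance $k^{-2}$ in orthonormal bases.
Define
\[
G=(\Lambda_1T_1,\dots,\Lambda_mT_m)\colon E_k\to\R^s .
\]
Thus $G$ has $s_d$ components of degree at most $d$ for each $d$.
With probability tending to $1$, we have $\|\Lambda_d\|\leq C_1$ for all $d$.

Fix $Y\in\s Y$ and an index $d$ with $s_d>0$, and condition on $\Lambda_1,\dots,\Lambda_{d-1}$.
The common kernel $N_d$ of the maps $\Lambda_j\,dT_j(Y)$, $j<d$, has codimension at most $S_{d-1}$.
By (b), $dT_d(Y)$ is bounded below by $\theta$ on a subspace of $N_d$ of some dimension $b$ with $s_d+\kappa k^2\leq b\leq D$.
On the image of this subspace, $k\Lambda_d$ is a standard Gaussian $s_d\times b$ matrix, and
\[
\sqrt b-\sqrt{s_d}\geq\frac{\kappa k}{2\sqrt n}.
\]
So with probability tending to $1$, uniformly in $Y$, the map $\Lambda_d\,dT_d(Y)$ has a right inverse with values in $N_d$ and of norm at most $4\sqrt n/(\kappa\theta)$.
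If this happens for every $d$, we can solve $dG(Y)\xi=v$ one block at a time, since a vector in $N_d$ does not affect the earlier blocks.
This produces a linear right inverse
\[
Q_Y\colon\R^s\to E_k,\qquad dG(Y)Q_Y=I,\qquad\|Q_Y\|\leq C_2 .
\]
By averaging, we can fix the $\Lambda_d$, with $\|\Lambda_d\|\leq C_1$, so that $Q_Y$ exists for all $Y$ in a subset $\s Y'$ containing at least half of $\s Y$.

\emph{Step 2: finding a common level set.}
Let $B_\eta$ be the ball of radius $\eta$ about the origin in $\R^s$.
For $Y\in\s Y'$ and $0<\rho<1$, consider
\[
\s B_Y=\{v\in B_\eta:\|Q_Yv\|_\infty\leq\rho\},\qquad\phi_Y(v)=G(Y+Q_Yv).
\]
By \eqref{eq:lip}, we have $\|d\phi_Y-I\|\leq C_3\rho$ on $\s B_Y$.
Choose $\rho$ so small that $\gamma=C_3\rho$ satisfies
\[
\gamma<1,\qquad\Bigl(\frac{1+2\gamma}{1-\gamma}\Bigr)^n\leq e^\kappa,\qquad\rho\sqrt n\leq\vep/4 .
\]
As $\s B_Y$ is convex, $\phi_Y$ is injective on it, and $|\det d\phi_Y|\geq(1-\gamma)^s$ there.

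We claim that $\s B_Y$ fills at least half of $B_\eta$ for a suitable $\eta$ independent of $k$ and $Y$.
Let $g$ be a standard Gaussian vector in $\R^s$ and let $A$ be a GUE tuple.
The covariance of $Q_Yg$ is at most $C_2^2I$, which is the covariance of $C_2kA$.
Hence $C_2kA$ is distributed as $Q_Yg$ plus an independent centred Gaussian, and Jensen's inequality gives
\[
\E\|Q_Yg\|_\infty\leq C_2k\,\E\|A\|_\infty .
\]
Moreover $\E\|g\|\geq\sqrt s/2$, which is at least a constant multiple of $k$ because $\varrho_m>2\kappa$.
The direction of $g$ is uniform and independent of its length.
So a uniformly distributed $v\in B_\eta$ satisfies
\[
\E\|Q_Yv\|_\infty\leq\eta\,\frac{\E\|Q_Yg\|_\infty}{\E\|g\|}\leq C_4\eta .
\]
The claim follows from Markov's inequality with $\eta=\rho/(2C_4)$.

Now choose $\zeta$ so small that (a) forces $\|G(Y)\|\leq\gamma\eta$.
Then all the sets $\phi_Y(\s B_Y)$ lie in the one ball $B_{(1+2\gamma)\eta}$, and
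\[
\vol\phi_Y(\s B_Y)\geq\tfrac12(1-\gamma)^s\vol B_\eta\geq\tfrac12e^{-\kappa k^2}\vol B_{(1+2\gamma)\eta}.
\]
Summing over $\s Y'$, we see that the points lying in at least $\frac14e^{-\kappa k^2}|\s Y|$ of these sets form a set of positive measure.
By Sard's theorem, one of them is a regular value $c$ of $G$.

\emph{Step 3: counting.}
For each $Y$ with $c\in\phi_Y(\s B_Y)$, the variety $G^{-1}(c)$ contains a point within $\rho\sqrt n\leq\vep/4$ of $Y$.
These points are $\vep/2$-separated and have norm at most $2\sqrt n$.
Lemma \ref{lem:var}, with $q=D-s$, gives
\[
\log|\s Y|\leq\log4+\kappa k^2+\sum_{d=1}^ms_d\log d+q\log m+k^2\psi_\vep(q/k^2).
\]
Summation by parts shows that
\[
\sum_{d=1}^ms_d\log d+q\log m=\sum_{d=1}^{m-1}(D-S_d)\log\Bigl(1+\frac1d\Bigr).
\]
Since $D-S_d\leq(n-\varrho_d+2\kappa)k^2+1$ and $q/k^2\to n-\varrho_m+2\kappa$, the result follows for large $k$.
\end{proof}

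\section{Choosing a Point on Each Orbit}\label{sec:orbit}

In this section $\s M$ is diffuse.
The relations are invariant under unitary conjugation, so their rank is at most $n-1$.
We supply the missing unit of rank by linear equations that can be met on every orbit.
For $A\in E_k$ define
\[
P_A\colon E_k\to M_k(\C)_{\mathrm{sa}},\qquad P_A(Y)=\sum_{j=1}^ni[Y_j,A_j].
\]
By traciality,
\begin{equation}\label{eq:dual}
\langle A,\ad_Y(H)\rangle=\langle H,P_A(Y)\rangle .
\end{equation}

\begin{lem}\label{lem:slice}
Let $\kappa>0$.
There is $\theta>0$ with the following property.
If $Y$ is a sufficiently good microstate and $A$ is a GUE tuple, then with probability at least $1/2$ we have $\|A\|_\infty\leq3$, and $Y$ has a unitary conjugate $Y'$ such that $P_A(Y')=0$ and $P_A\circ\ad_{Y'}$ has at least $(1-2\kappa)k^2$ singular values $\geq\theta$.
\end{lem}

\begin{proof}
Let $\varphi(A)=\max_U\langle A,UYU^*\rangle$ be the support function of the orbit of $Y$.
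It is convex and $\sqrt n$-Lipschitz.
Gaussian integration by parts and Section \ref{ssec:tools}(iii) give
\[
k^{-2}\,\E\Tr\nabla^2\varphi(A)\leq\E\langle A,\nabla\varphi(A)\rangle\leq n .
\]
So for large $k$, with probability at least $1/2$, we have $\|A\|_\infty\leq3$ and $\varphi$ has a second order expansion at $A$ with $\Tr\nabla^2\varphi(A)\leq4nk^2$.
Fix such an $A$, and let $Y'$ be a point of the orbit where the maximum is attained.
Then $Y'=\nabla\varphi(A)$, and $P_A(Y')=0$ by \eqref{eq:dual} and the first order condition for a maximum.

Let $H$ be self-adjoint and put $\xi=\ad_{Y'}(H)$.
For $\lambda>0$,
\begin{align*}
\varphi(A+t\lambda\xi)&\geq\langle A+t\lambda\xi,\,e^{itH}Y'e^{-itH}\rangle\\
&=\varphi(A)+t\lambda\langle\xi,Y'\rangle+t^2\Bigl(\lambda\|\xi\|_2^2+\tfrac12\langle H,P_A(\xi)\rangle\Bigr)+O(t^3).
\end{align*}
Comparing with the expansion of $\varphi$ at $A$ yields
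\begin{equation}\label{eq:second}
\lambda^2\langle\xi,\nabla^2\varphi(A)\xi\rangle\geq2\lambda\|\xi\|_2^2+\langle H,P_A(\xi)\rangle .
\end{equation}
Put $L=4n/\kappa$.
The Hessian is positive, so at most $\kappa k^2$ of its eigenvalues exceed $L$.
By Lemma \ref{lem:sv}, $\ad_{Y'}$ is bounded below by some $\theta_0>0$ on a subspace of codimension at most $\kappa k^2$.
Hence there is a subspace of codimension at most $2\kappa k^2$ on which both
\[
\|\xi\|_2\geq\theta_0\|H\|_2\qquad\text{and}\qquad\langle\xi,\nabla^2\varphi(A)\xi\rangle\leq L\|\xi\|_2^2 .
\]
On this subspace, \eqref{eq:second} with $\lambda=1/L$ gives
\[
\|H\|_2\,\|P_A(\xi)\|_2\geq-\langle H,P_A(\xi)\rangle\geq\frac{\|\xi\|_2^2}{L}\geq\frac{\theta_0^2}{L}\|H\|_2^2 .
\]
We may take $\theta=\theta_0^2/L$.
\end{proof}

The new equations are essentially independent of the relations.

\begin{lem}\label{lem:add}
Let $F$ be a self-adjoint tuple of relations, $r=\rank\partial F(X)$, and $\kappa>0$.
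There is $\theta'>0$ such that, for sufficiently good $Y$ and for $A,Y'$ as in Lemma \ref{lem:slice}, the derivative of $(P_A,F)$ at $Y'$ has at least $(1+r-4\kappa)k^2$ singular values $\geq\theta'$.
\end{lem}

\begin{proof}
Choose $\theta$ that works in both Lemma \ref{lem:sv} and Lemma \ref{lem:slice}, and put $C=6\sqrt n$, so that $\|P_A\|\leq C$.
By equivariance,
\[
dF(Y')\ad_{Y'}(H)=(i[H,F_j(Y')])_j .
\]
As a map of $H$, this has squared Hilbert--Schmidt norm at most $2k^2\|F(Y')\|_2^2$.
Since $F(X)=0$, for sufficiently good microstates at most $\kappa k^2$ of its singular values exceed $\theta^2/(4C)$.
So there is a subspace $U_1\subset M_k(\C)_{\mathrm{sa}}$ of dimension at least $(1-3\kappa)k^2$ on which
\[
\|P_A\ad_{Y'}(H)\|_2\geq\theta\|H\|_2,\qquad\|dF(Y')\ad_{Y'}(H)\|_2\leq\frac{\theta^2}{4C}\|H\|_2 .
\]
There is also a subspace $U_2\subset E_k$ of dimension at least $(r-\kappa)k^2$ on which $dF(Y')$ is bounded below by $\theta$.
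For $H\in U_1$, $\xi\in U_2$ and $w=\ad_{Y'}(H)+\xi$, we get
\[
\|P_Aw\|_2\geq\theta\|H\|_2-C\|\xi\|_2,\qquad\|dF(Y')w\|_2\geq\theta\|\xi\|_2-\frac{\theta^2}{4C}\|H\|_2 .
\]
Therefore
\[
\frac{\theta}{2C}\|P_Aw\|_2+\|dF(Y')w\|_2\geq\frac{\theta^2}{4C}\|H\|_2+\frac\theta2\|\xi\|_2 .
\]
In particular $(H,\xi)\mapsto w$ is injective, so its range has dimension at least $(1+r-4\kappa)k^2$.
As $\|w\|_2\leq2\sqrt n\|H\|_2+\|\xi\|_2$, the map $(P_A,dF(Y'))$ is bounded below on this range by a constant depending only on $\theta$ and $n$.
\end{proof}

\section{Main Result}\label{sec:MR}

We now combine the two preceding sections.
Part (i) below is the microstates statement of \cite[Theorem 6.9]{J16} and \cite[Theorem 2.5]{S16} with the determinant hypothesis removed.

\begin{thm}\label{thm:MR}
Let $X=(X_1,\dots,X_n)$ be self-adjoint generators of $(\s M,\tau)$.
\begin{enumerate}[(i)]
\item If $F$ is a finite tuple of polynomials with $F(X)=0$, then $X$ is $\alpha$-bounded for $\alpha=n-\rank\partial F(X)$.
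\item If $\s M$ is diffuse, then
\[
h(\s M)\leq\sum_{d=1}^\infty b_d\log\Bigl(1+\frac1d\Bigr).
\]
In particular $\s M$ is strongly $1$-bounded whenever $\sum_db_d/d<\infty$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Let $m\geq1$ bound the degree of $F$, so that $\rank\partial F(X)\leq r_m$.
If $r_m=0$, the claim is the volume bound for covering a ball in $E_k$.
Otherwise fix $0<\vep<1$ and a small $\kappa>0$, and take $T_d=F^{(d)}$ and $\varrho_d=r_d$.
Lemma \ref{lem:sv} provides $\theta$, and Proposition \ref{prop:count} then provides $\zeta$.
Sufficiently good microstates satisfy (a) and (b) of that proposition, so it bounds every $\vep$-separated set of them.
Letting $\kappa\to0$ gives
\[
\bb K_\vep(X)\leq n\log m+\psi_\vep(n-r_m).
\]
The right side is $(n-r_m)|\log\vep|$ plus a constant independent of $\vep$.

(ii) We may assume that the series converges, so that $b_m\to0$.
Fix $0<\vep<1$, $m\geq1$, and a small $\kappa>0$.
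We will apply Proposition \ref{prop:count} with $4\kappa$ in place of $\kappa$ and with
\[
T_d=(P_A,F^{(d)}),\qquad\varrho_d=1+r_d\qquad(1\leq d\leq m).
\]
These maps satisfy \eqref{eq:lip} uniformly over $\|A\|_\infty\leq3$.
Lemma \ref{lem:add} supplies a lower bound $\theta'$ for the singular values, and the proposition then supplies $\zeta$.
Choose $\ell,\gamma$ so that for large $k$ the lemmas of Section \ref{sec:orbit} apply on $\Gamma(X;\ell,k,\gamma)$, and so that $\|F^{(d)}(Y)\|_2\leq\zeta$ there for all $d\leq m$.

Take a maximal family in $\Gamma(X;\ell,k,\gamma)$ whose unitary orbits are at mutual distance at least $\vep$.
By averaging, there is a single $A$ for which the conclusion of Lemma \ref{lem:slice} holds for at least half of this family.
The corresponding conjugates $Y'$ form an $\vep$-separated set.
They satisfy (a) because $P_A(Y')=0$, and they satisfy (b) by Lemma \ref{lem:add}.
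Since $n-\varrho_d=b_d$, we obtain
\[
h_\vep(X)\leq\sum_{d=1}^{m-1}(b_d+8\kappa)\log\Bigl(1+\frac1d\Bigr)+\psi_\vep(b_m+8\kappa)+8\kappa .
\]
Let $\kappa\to0$ and then $m\to\infty$, so that $\psi_\vep(b_m)\to0$.
The resulting bound does not depend on $\vep$.
\end{proof}

\begin{cor}\label{cor:A}
Let $\s A$ be a weakly dense unital $*$-subalgebra of a diffuse $(\s M,\tau)$, presented by $n$ self-adjoint generators and relations of degree at most $m$.
If $\beta_1^{(2)}(\s A,\tau)=0$, then $\s M$ is strongly $1$-bounded and $h(\s M)\leq(n-1)\log m$.
\end{cor}

\begin{proof}
By \eqref{eq:betti} and the sentence following it, $b_d=0$ for $d\geq m$.
Also $b_d\leq n-1$ for all $d$.
\end{proof}

\begin{cor}\label{cor:G}
Let $\bb G$ be an infinite discrete group or unimodular discrete quantum group such that $\C[\bb G]$ is a finitely presented algebra and $\beta_1^{(2)}(\bb G)=0$.
Then $\s L\bb G$ is strongly $1$-bounded.
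Hence each of its finite self-adjoint generating tuples has $\delta_0\leq1$, and it is not isomorphic to an interpolated free group factor.
\end{cor}

\begin{proof}
The Haar trace is faithful on $\C[\bb G]$.
As $\bb G$ is infinite, $\beta_0^{(2)}(\bb G)=0$ \cite{K11}, so $\s L\bb G$ is diffuse.
Finite presentability does not depend on the finite generating set, so Corollary \ref{cor:A} applies.
The last assertions follow from \cite[Corollaries 3.5 and 3.8]{J07}.
\end{proof}

\begin{ex}
Let $\Gamma$ be an infinite group with $g$ generators, relators of length at most $\ell$ where $\ell\geq2$, and $\beta_1^{(2)}(\Gamma)=0$.
Use the $2g$ real and imaginary parts of the generators.
The unitarity relations are quadratic and have rank at least $g$, so $b_d\leq g-1$ for $d\geq2$.
Theorem \ref{thm:MR} gives
\[
h(\s L\Gamma)\leq g\log2+(g-1)\log\ell .
\]
\end{ex}

\begin{ex}
The algebra of a unimodular free orthogonal quantum group $\bb FO(Q)$, with $Q\in\mathrm{GL}_N(\C)$ and $N\geq3$, has $N^2$ self-adjoint generators and quadratic relations (see \cite{E20} for the symplectic case).
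Its first $L^2$-Betti number vanishes \cite{Ve12,B13}.
We recover the main results of \cite{BV18,E20}, together with the bound
\[
h(\s L\bb FO(Q))\leq(N^2-1)\log2 .
\]
In the same way, the vanishing theorem of \cite{KRVV} lets us apply Corollary \ref{cor:G} to the dual of the quantum automorphism group of any finite dimensional C$^*$-algebra of dimension at least $4$, with its Markov trace.
\end{ex}

We finish by showing that the summability in Theorem \ref{thm:MR}(ii) cannot be weakened to $b_d\to0$, so that finite presentation cannot be dropped from Corollary \ref{cor:A}.
This relies on the theorem, announced in \cite{O2}, that every II$_1$ factor with separable predual is generated by two self-adjoint elements.
Nothing above depends on it.

\begin{prop}\label{prop:sharp}
Every \emph{II}$_1$ factor $\s M$ with separable predual, for instance $\s L\bb F_2$, contains a finitely generated weakly dense $*$-subalgebra $\s A$ with $\beta_1^{(2)}(\s A,\tau)=0$.
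\end{prop}

\begin{proof}
Embed in $\s M$ the hyperfinite crossed product for the map $z\mapsto z+1$ on the $2$-adic integers, with implementing unitary $u$.
Let $p_k$ be the indicator function of the multiples of $2^k$.
The elements $u^ip_ku^{-j}$, $0\leq i,j<2^k$, span unital matrix algebras $B_k$, which increase with $k$.
Let $e$ be the indicator function of the points of odd valuation.

The $*$-algebra generated by $u$ and $e$ contains every $B_k$.
Indeed, $z$ is even exactly when $z$ or $z+2$ has odd valuation.
So if $e'$ denotes $p_ke$ for even $k$ and $p_k(1-e)$ for odd $k$, then $p_{k+1}$ is the join of $e'$ and its translate by $2^{k+1}$.

Let $\s C_k$ be the set of pairs of self-adjoint contractions in $p_k\s Mp_k$, and choose $c_k\in\s C_k$ generating this corner.
Then $B_k$ and $c_k$ generate $\s M$.
Given $k$ and $\eta>0$, we claim that for large $l$ there is a map $f\colon\s C_l\to\s C_k$, given by polynomials with coefficients in $B_l$, such that
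\[
p_lf(c)p_l=c\quad(c\in\s C_l),\qquad\|f(c_l)-c_k\|_2<\eta .
\]
Complete the polynomials with coefficients in $B_l$ in the supremum norm over $\s C_l$.
This gives a C$^*$-algebra mapping onto $C^*(B_l,c_l)$.
By Kaplansky's theorem and lifting, there is a pair $g$ of polynomials whose values on $\s C_l$ are self-adjoint contractions and for which $g(c_l)$ is as close to $c_k$ in $2$-norm as we wish.
Since $\tau(p_l)\to0$, the map $f(c)=c+(p_k-p_l)g(c)(p_k-p_l)$ proves the claim.

Choose inductively $k_1<k_2<\cdots$ and such maps $f_j\colon\s C_{k_{j+1}}\to\s C_{k_j}$.
Each $f_j$ is Lipschitz in $2$-norm.
If the errors decrease fast enough, the limits
\[
y_j=\lim_{i\to\infty}f_j\circ\dots\circ f_{i-1}(c_{k_i})
\]
exist, and $y_j$ is so close to $c_{k_j}$ that the first $j$ terms of a fixed $2$-norm dense sequence in $\s M$ are within $1/j$ of $W^*(B_{k_j},y_j)$.
We have $y_j=f_j(y_{j+1})$ and $y_{j+1}=p_{k_{j+1}}y_jp_{k_{j+1}}$.
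So the $*$-algebra $\s A$ generated by $u$, $e$ and $y_1$ contains every $y_j$ and is weakly dense.

For $k=k_j$, the algebra $\s A$ is generated by $B_k$ and five elements of $p_k\s Ap_k$: the element $u^{2^k}p_k$, its adjoint, $ep_k$, and the two entries of $y_j$.
Consider derivations from $\s A$ to the coarse bimodule $\s H$.
Their values on an $n$-tuple of self-adjoint generators form the common kernel of the Jacobians $\partial F^{(d)}$, which has dimension $1+\lim_db_d$.
Every derivation is the sum of an inner one and one that vanishes on $B_k$.
The inner derivations contribute dimension $1$.
A derivation vanishing on $B_k$ is determined by five values in $p_k\s Hp_k$, a module of dimension $4^{-k}$.
Thus $\lim_db_d\leq5\cdot4^{-k_j}$ for every $j$, and \eqref{eq:betti} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{B13}
J.\ Bichon,
\emph{``Hochschild Homology of Hopf Algebras and Free Yetter--Drinfeld Resolutions of the Counit''},
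Compos.\ Math.\ 149 (2013), 658--678.

\bibitem{BEHY}
M.\ Brannan, F.\ Elzinga, S.\ J.\ Harris, \& M.\ Yamashita,
\emph{``Crossed Product Equivalence of Quantum Automorphism Groups''},
arXiv:2202.04714.

\bibitem{BV18}
M.\ Brannan \& R.\ Vergnioux,
\emph{``Orthogonal Free Quantum Group Factors are Strongly 1-Bounded''},
Adv.\ Math.\ 329 (2018), 133--156.

\bibitem{C23}
I.\ Charlesworth, R.\ de Santiago, B.\ Hayes, D.\ Jekel, S.\ Kunnawalkam Elayavalli, \& B.\ Nelson,
\emph{``Strong 1-Boundedness, $L^2$-Betti Numbers, Algebraic Soficity, and Graph Products''},
arXiv:2305.19463.

\bibitem{CS05}
A.\ Connes \& D.\ Shlyakhtenko,
\emph{``$L^2$-Homology for von Neumann Algebras''},
J.\ Reine Angew.\ Math.\ 586 (2005), 125--168.

\bibitem{DS01}
K.\ R.\ Davidson \& S.\ J.\ Szarek,
\emph{``Local Operator Theory, Random Matrices and Banach Spaces''},
in Handbook of the Geometry of Banach Spaces I, North-Holland, 2001, 317--366.

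\bibitem{ES05}
G.\ Elek \& E.\ Szab\'o,
\emph{``Hyperlinearity, Essentially Free Actions and $L^2$-Invariants. The Sofic Property''},
Math.\ Ann.\ 332 (2005), 421--441.

\bibitem{E20}
F.\ Elzinga,
\emph{``Strong $1$-Boundedness of Unimodular Free Orthogonal Quantum Groups''},
arXiv:2006.13648.

\bibitem{EG}
L.\ C.\ Evans \& R.\ F.\ Gariepy,
\emph{``Measure Theory and Fine Properties of Functions''},
CRC Press, 1992.

\bibitem{H18}
B.\ Hayes,
\emph{``1-Bounded Entropy and Regularity Problems in von Neumann Algebras''},
Int.\ Math.\ Res.\ Not.\ IMRN (2018), no.\ 1, 57--137.

\bibitem{HJK1}
B.\ Hayes, D.\ Jekel, \& S.\ Kunnawalkam Elayavalli,
\emph{``Property (T) and Strong 1-Boundedness for von Neumann Algebras''},
arXiv:2107.03278.

\bibitem{HJK2}
B.\ Hayes, D.\ Jekel, \& S.\ Kunnawalkam Elayavalli,
\emph{``Vanishing First Cohomology and Strong 1-Boundedness for von Neumann Algebras''},
arXiv:2110.12324.

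\bibitem{HK26}
B.\ Hayes \& S.\ Kunnawalkam Elayavalli,
\emph{``Strongly 1-Bounded Inner Amenable Groups''},
arXiv:2603.14359.

\bibitem{J07}
K.\ Jung,
\emph{``Strongly 1-Bounded von Neumann Algebras''},
Geom.\ Funct.\ Anal.\ 17 (2007), 1180--1200.

\bibitem{J16}
K.\ Jung,
\emph{``The Rank Theorem and $L^2$-Invariants in Free Entropy: Global Upper Bounds''},
arXiv:1602.04726.

\bibitem{K08}
D.\ Kyed,
\emph{``$L^2$-Homology for Compact Quantum Groups''},
Math.\ Scand.\ 103 (2008), 111--129.

\bibitem{K11}
D.\ Kyed,
\emph{``On the Zeroth $L^2$-Homology of a Quantum Group''},
M\"unster J.\ Math.\ 4 (2011), 119--128.

\bibitem{KRVV}
D.\ Kyed, S.\ Raum, S.\ Vaes, \& M.\ Valvekens,
\emph{``$L^2$-Betti Numbers of Rigid C$^*$-Tensor Categories and Discrete Quantum Groups''},
Anal.\ PDE 10 (2017), 1757--1791.

\bibitem{L15}
M.\ Lotz,
\emph{``On the Volume of Tubular Neighborhoods of Real Algebraic Varieties''},
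Proc.\ Amer.\ Math.\ Soc.\ 143 (2015), 1875--1889.

\bibitem{MS25}
B.\ Major \& D.\ Shlyakhtenko,
\emph{``Establishing Strong 1-Boundedness via Non-Microstates Free Entropy Techniques''},
arXiv:2510.07558.

\bibitem{MS87}
A.\ Morgan \& A.\ Sommese,
\emph{``A Homotopy for Solving General Polynomial Systems that Respects $m$-Homogeneous Structures''},
Appl.\ Math.\ Comput.\ 24 (1987), 101--113.

\bibitem{O1}
OpenAI,
\emph{``An Isomorphism of the Free Group Factors''},
Preprint, github.com/openai/math, 2026.

\bibitem{O2}
OpenAI,
\emph{``Relative Generation and the Generator Problem for Finite Factors''},
Preprint, github.com/openai/math, 2026.

\bibitem{S16}
D.\ Shlyakhtenko,
\emph{``Von Neumann Algebras of Sofic Groups with $\beta_1^{(2)}=0$ are Strongly 1-Bounded''},
arXiv:1604.08606.

\bibitem{Ve12}
R.\ Vergnioux,
\emph{``Paths in Quantum Cayley Trees and $L^2$-Cohomology''},
Adv.\ Math.\ 229 (2012), 2686--2711.

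\bibitem{YC04}
Y.\ Yomdin \& G.\ Comte,
\emph{``Tame Geometry with Application in Smooth Analysis''},
Lecture Notes in Math.\ 1834, Springer, 2004.

\end{thebibliography}
\end{document}
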